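\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ov}{\operatorname{ov}}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\title{How Far Are Gross Substitutes from Submodular Valuations?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gross substitutes (GS) valuations form a proper subclass of the submodular valuations. Dobzinski, Feige, Feldman and Paes Leme asked for the best ratio within which the smaller class approximates the larger one pointwise. They placed it between $\Omega(\frac{\log m}{\log\log m})$ and $\tilde O(\sqrt m)$, where $m$ is the number of items.

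We show that neither bound is tight. Our main result is a lower bound of $m^{1/4-o(1)}$. It holds even against sums of GS valuations, and in particular against matroid rank sums. It rests on a linear inequality that all GS valuations satisfy and that a log-determinant function violates by a polynomial factor.

We also prove an upper bound of $\tilde O(m^{1/3})$. The approximating function has a short description, so every submodular valuation has an $\tilde O(m^{1/3})$-sketch. This matches the lower bound of Balcan and Harvey for sketches up to logarithmic factors.
\end{abstract}

\section{Introduction}

Let $M$ be a set of $m$ items. A \emph{valuation} is a monotone function $f:2^M\to\reals_{\ge0}$ with $f(\emptyset)=0$. Lehmann, Lehmann and Nisan~\cite{LLN} arranged the valuations without complementarities in a hierarchy that includes
\[
GS\subsetneq Submodular\subsetneq XOS\subsetneq Subadditive .
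\]
The first class consists of the gross substitutes valuations of Kelso and Crawford~\cite{KC}, for which Walrasian equilibria always exist. The following notion measures how much is lost by passing from one class to another.

\begin{definition}
A set function $g$ \emph{approximates} $f$ within a ratio $\rho$ if $g\le f\le\rho g$ pointwise. One class approximates another within $\rho$ if each member of the second is approximated within $\rho$ by a member of the first.
\end{definition}

Two of the three steps of the hierarchy are understood in this sense. The ratio between XOS and Subadditive is $\Theta(\log m)$~\cite{D07,BR}, and the ratio between Submodular and XOS is $\tilde\Theta(\sqrt m)$~\cite{BDFKNR,GHIM}. The remaining step was studied by Dobzinski, Feige, Feldman and Paes Leme~\cite{DFFP}. They proved a lower bound of $\Omega(\frac{\log m}{\log\log m})$ using a budget additive valuation, and showed that budget additive valuations give nothing more. Their general upper bound is $\tilde O(\sqrt m)$, and it applies to all subadditive valuations. We know of no later improvement to either bound. We show that the ratio is polynomial.

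\begin{theorem}[Main Result]\label{thm:main}
For every sufficiently large $m$ there is a submodular valuation on $m$ items that no GS valuation, and no sum of GS valuations, approximates within a ratio better than
\[
m^{1/4}\cdot\exp\bigl(-O(\sqrt{\log m\log\log m})\bigr)=m^{1/4-o(1)} .
\]
\end{theorem}

Sums of GS valuations include the matroid rank sums (MRS). How well MRS approximates submodular valuations was asked in~\cite{DDSSS} and again in~\cite{DFFP}, and Theorem~\ref{thm:main} shows that this ratio is polynomial too.\footnote{All singletons have the same value in our construction. Hence the bound $O(\max_xf(x)/\min_xf(x))$ for MRS, mentioned in passing at the end of~\cite{DDSSS}, needs a further hypothesis, such as that all values are integer multiples of the smallest singleton value.}

The lower bound of~\cite{DFFP} is proved by symmetrization. Ours uses prices. Offer a GS buyer a fractional supply of each item, and consider the lowest prices that clear this market. The buyer demands whole items, so a small additive change in the supply can always be offset by a small multiplicative one (Corollary~\ref{cor:prices}).

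We apply this fact to $k$ items that are nearly orthogonal unit vectors. Let $H$ consist of the items in a thin slab around a random hyperplane. By doubling the width of the slab repeatedly, we show that under any GS valuation, an item far from the slab has marginal value given $H$ that is on average only a $k^{-1+o(1)}$ fraction of the value of all $k$ items. Under a suitable log-determinant function the fraction is $k^{-o(1)}$. To turn this gap in marginal values into a gap in values, we glue $4k^3$ copies together, adapting the matroid construction of Balcan and Harvey~\cite{BH}.

The hard valuation cannot be a coverage function, since coverage functions are sums of GS valuations. A separate argument gives a polynomial gap for coverage as well, where the bound in~\cite{DFFP} was again $\Omega(\frac{\log m}{\log\log m})$. We have not optimized its exponent.

\begin{theorem}\label{thm:coverage}
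GS does not approximate the class of coverage valuations within a ratio better than $\Omega(m^{1/1600})$.
\end{theorem}

\paragraph{Approximating Submodular by GS.}
Given Theorem~\ref{thm:main}, one might guess that the true ratio is $\tilde\Theta(\sqrt m)$, as it is when GS approximates XOS. This is false.

\begin{theorem}\label{thm:upper}
Every submodular valuation is approximated by a GS valuation within a ratio of $O(m^{1/3}\log^{10/3}m)$.
\end{theorem}

The earlier upper bounds rely on ellipsoidal approximation~\cite{GHIM,BDFKNR}. We instead partition the items into dense cells and a sparse remainder, and discard the items that are nearly spanned by a random sample of the cells. The resulting functions are simple enough to settle two further questions up to logarithmic factors. A \emph{$\rho$-sketch} of $f$ is a function with a description of polynomial size that approximates $f$ within $\rho$.

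\begin{corollary}\label{cor:sketch}
Every submodular valuation has an $O(m^{1/3}\log^{4/3}m)$-sketch, and is approximated by a coverage valuation within a ratio of $O(m^{1/3}\log^{10/3}m)$.
\end{corollary}

For both problems the known upper bound was $\tilde O(\sqrt m)$~\cite{GHIM,DDSSS}, and for both there is a lower bound of $\tilde\Omega(m^{1/3})$~\cite{BH,DDSSS}.\footnote{The open questions of~\cite{DFFP} quote $\Omega(\sqrt m)$ for the approximation of GS by coverage. The argument given there goes through~\cite{BH} and yields $\tilde\Omega(m^{1/3})$.} Our statements concern existence only. Polynomially many value queries cannot produce a sketch with ratio below $\tilde\Omega(\sqrt m)$~\cite{GHIM}.

\paragraph{Open Questions.}
We do not determine the exponent of the ratio between GS and Submodular. It lies between $1/4$ and $1/3$, and the same holds with MRS in place of GS. By~\cite{BH}, an exponent below $1/3$ would require approximating functions that have no short description. For the approximation of coverage by GS, the interval left by Theorems~\ref{thm:coverage} and~\ref{thm:upper} is much wider.

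\section{Preliminaries}

We write $f(x\mid S)=f(S\cup\{x\})-f(S)$. For a vector $p$ indexed by items we write $p(S)=\sum_{x\in S}p_x$, and $\one_S$ is the indicator vector of $S$. Vectors are compared coordinatewise. We use the following classes of valuations.
\begin{itemize}
\item $f$ is \emph{submodular} if $f(x\mid T)\le f(x\mid S)$ whenever $S\subseteq T$. Such an $f$ satisfies $f(S)\le f(T)+\sum_{x\in S}f(x\mid T)$ for all $S$ and $T$.
\item $f$ is \emph{coverage} if each item covers a subset of a weighted universe, and $f(S)$ is the weight covered by $S$. This class is closed under nonnegative combinations.
\item $f$ is a \emph{matroid rank sum} if it is a nonnegative combination of matroid rank functions.
\end{itemize}
The \emph{demand} $D(p)$ of a valuation $g$ at prices $p$ is the family of sets that maximize $g(S)-p(S)$.

\begin{definition}\label{def:gs}
A valuation $g$ is \emph{gross substitutes} if, whenever $p\le q$ and $S\in D(p)$, some set in $D(q)$ contains $\{x\in S:p_x=q_x\}$.
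\end{definition}

\paragraph{GS properties.}
We need two known results. The \emph{convolution} of $g$ and $g'$ is the function $S\mapsto\max_{T\subseteq S}(g(T)+g'(S\setminus T))$.

\begin{lemma}[\cite{GS,LLN,Murota}]\label{lem:closure}
GS valuations are submodular. They include additive valuations and matroid rank functions. The class is closed under positive scaling, restriction to a subset of the items, and convolution.
\end{lemma}

\begin{lemma}[The law of aggregate demand \cite{HM}]\label{lem:lad}
If $g$ is GS, $p\le q$, $D(p)=\{S\}$ and $D(q)=\{T\}$, then $|T|\le|S|$.
\end{lemma}

\section{Lower Bounds via Clearing Prices}

Fix a GS valuation $g$ on a set $G$ of items.

\begin{definition}
For a \emph{supply} $\mu\in\reals_{\ge0}^G$ let
\[
\Psi_\mu(p)=\max_{S\subseteq G}\bigl(g(S)-p(S)\bigr)+\sum_{x\in G}\mu(x)p_x .
\]
The \emph{clearing price} $p[\mu]$ is a minimizer of $\Psi_\mu$ over $[0,g(G)]^G$ whose sum of coordinates is smallest.
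\end{definition}

This is the usual potential for Walrasian prices~\cite{Ausubel}, with one buyer and a fractional supply. The next lemma refines the familiar fact that prices fall when supply grows. The integrality of $c$ is what we shall exploit.

\begin{lemma}\label{lem:prices}
Let $\mu,\nu$ be supplies and let $E=\{x:p_x[\mu]>p_x[\nu]\}$. If $E\ne\emptyset$, then there is an integer $c$ with $\mu(E)<c\le\nu(E)$.
\end{lemma}

\begin{proof}
Write $p=p[\mu]$ and $q=p[\nu]$. Let $c=\max_{S\in D(p)}|S\cap E|$ and $c'=\min_{S\in D(q)}|S\cap E|$. For small $\epsilon>0$, the vectors $p'=p-\epsilon\one_E$ and $q'=q+\epsilon\one_E$ lie in $[0,g(G)]^G$, and $p'$ exceeds $q'$ exactly on $E$. Every set in $D(p')$ lies in $D(p)$ and has $c$ items in $E$. Every set in $D(q')$ lies in $D(q)$ and has $c'$ items in $E$. Therefore
\[
\Psi_\mu(p')-\Psi_\mu(p)=\epsilon(c-\mu(E)),\qquad
\Psi_\nu(q')-\Psi_\nu(q)=\epsilon(\nu(E)-c').
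\]
Both differences are nonnegative. The first is positive, because $p'$ has a smaller sum than $p$. It remains to show that $c\le c'$.

Add the same small generic positive vector to $p'$, $q'$ and $\max(p',q')$. The three demands become single sets $S$, $T$ and $W$, respectively, with $|S\cap E|=c$ and $|T\cap E|=c'$. The third price vector agrees with the first on $E$ and with the second outside $E$. By Definition~\ref{def:gs}, $W$ contains both $S\cap E$ and $T\setminus E$. By Lemma~\ref{lem:lad}, $|W|\le|T|$. Hence $c\le c'$.
\end{proof}

Taking $\mu=\nu$ shows that the clearing price is unique. It is a semialgebraic function of $\mu$, so all events below are measurable.

\begin{corollary}\label{cor:prices}
Let $\mu,\nu$ be supplies.
\begin{enumerate}
\item[(a)] If $0<\theta<1$ and $\nu(E)\le\theta\mu(E)+1-\theta$ for every $E\subseteq G$, then $p[\mu]\le p[\nu]$.
\item[(b)] $\sum_x\mu(x)p_x[\mu]\le g(G)$.
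\item[(c)] If $\mu\le\one_G$ and $\mu(G\setminus H)<1$, then $g(x\mid H)\le p_x[\mu]$ for every $x$.
\end{enumerate}
\end{corollary}

\begin{proof}
If (a) fails, Lemma~\ref{lem:prices} gives a set $E$ and an integer $c\ge1$ with $c\le\nu(E)<\theta c+1-\theta\le c$, which is absurd. For (b), the sum is at most $\Psi_\mu(p[\mu])\le\Psi_\mu(0)=g(G)$.

For (c), every $E$ satisfies $\mu(E)<|E\cap H|+1$, so Lemma~\ref{lem:prices} gives $p[\one_H]\le p[\mu]$. The prices that are $0$ on $H$ and $g(G)$ elsewhere show that $\min\Psi_{\one_H}\le g(H)$. Thus for $x\notin H$,
\[
g(H\cup\{x\})-p_x[\one_H]\le\Psi_{\one_H}(p[\one_H])\le g(H).
\]
For $x\in H$ there is nothing to prove.
\end{proof}

We now give the items a geometry. Let $k=|G|$ be sufficiently large, and put $L=\lceil10\ln k\rceil$ and $n=2L^5$. Fix unit vectors $u_x\in\reals^n$, for $x\in G$, such that
\[
|\langle u_x,u_y\rangle|\le L^{-2}\qquad(x\ne y).
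\]
They exist because, by Hoeffding's inequality, two random vectors in $\{\pm n^{-1/2}\}^n$ violate this bound with probability at most $2e^{-L}\le2k^{-10}$. For $w\in\reals^n$ and a width $s>0$, define the supply
\[
\mu_s^w(x)=\exp\bigl(-|\langle u_x,w\rangle|/s\bigr).
\]
From here on $w$ is a standard Gaussian vector, so each $\langle u_x,w\rangle$ is a standard normal variable. The key lemma compares the widths $s$ and $2s$.

\begin{lemma}\label{lem:double}
Let $s>0$ and $0<a\le\frac1{4L}$. With probability at least $1-k^{-3}$,
\[
p[a\mu_s^w]\le p\bigl[\tfrac a{32}\mu_{2s}^w\bigr].
\]
\end{lemma}

\begin{proof}
For $0\le j\le L$ let $\alpha_j=ae^{-j/L}$ and $\beta_j=\frac a{32}e^{j/L}$. Both are at most $a$. Define
\[
E_j(w)=\{x:\ p_x[\alpha_j\mu_s^w]>p_x[\beta_j\mu_{2s}^w]\}.
\]
We must show that $E_0(w)$ is usually empty. Since $\beta_j/\alpha_j\le e^2/32<1/4$, Lemma~\ref{lem:prices} gives
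\begin{equation}\label{eq:quarter}
\mu_s^w(E_j(w))\le\tfrac14\,\mu_{2s}^w(E_j(w)).
\end{equation}

Fix an item $x$ and let $w'=w-\frac12\langle u_x,w\rangle u_x$. This halves the inner product with $u_x$, so $\mu_s^{w'}(x)=\mu_{2s}^w(x)$. We claim that for $j<L$,
\begin{equation}\label{eq:stable}
|\langle u_x,w\rangle|\le Ls\quad\Longrightarrow\quad E_j(w)\subseteq E_{j+1}(w').
\end{equation}
Let $\theta=e^{-1/(2L)}$. Under the hypothesis, every $y\ne x$ has $|\langle u_y,w-w'\rangle|\le s/(2L)$. Passing from $w$ to $w'$ therefore changes $\mu_s(y)$ and $\mu_{2s}(y)$ by factors between $\theta$ and $1/\theta$. As $\alpha_{j+1}=\theta^2\alpha_j$ and $\beta_j=\theta^2\beta_{j+1}$, we get
\[
\alpha_{j+1}\mu_s^{w'}(y)\le\theta\alpha_j\mu_s^w(y),\qquad
\beta_j\mu_{2s}^w(y)\le\theta\beta_{j+1}\mu_{2s}^{w'}(y)\qquad(y\ne x).
\]
For $y=x$, both left-hand sides are at most $a\le1-\theta$. Corollary~\ref{cor:prices}(a) now gives
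\[
p[\alpha_j\mu_s^w]\le p[\alpha_{j+1}\mu_s^{w'}],\qquad
p[\beta_{j+1}\mu_{2s}^{w'}]\le p[\beta_j\mu_{2s}^w],
\]
and \eqref{eq:stable} follows.

When the hypothesis of \eqref{eq:stable} fails, $\mu_{2s}^w(x)\le e^{-L/2}\le k^{-5}$. Also, the density of $w'$ is everywhere at most twice that of $w$, because $w'$ arises by halving one coordinate of $w$ in an orthonormal basis. Hence
\begin{align*}
\Ex\bigl[\mu_{2s}^w(x)\,\one\{x\in E_j(w)\}\bigr]
&\le k^{-5}+\Ex\bigl[\mu_s^{w'}(x)\,\one\{x\in E_{j+1}(w')\}\bigr]\\
&\le k^{-5}+2\,\Ex\bigl[\mu_s^{w}(x)\,\one\{x\in E_{j+1}(w)\}\bigr].
\end{align*}
Let $\varepsilon_j=\Ex[\mu_{2s}^w(E_j(w))]$. Summing over $x$ and applying \eqref{eq:quarter}, we obtain $\varepsilon_j\le k^{-4}+\varepsilon_{j+1}/2$. Since $\varepsilon_L\le k$, it follows that $\varepsilon_0\le2k^{-4}+k2^{-L}\le k^{-3}$. If $E_0(w)$ is nonempty, then $\mu_{2s}^w(E_0(w))\ge1/\beta_0\ge1$ by Lemma~\ref{lem:prices}. Markov's inequality completes the proof.
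\end{proof}

Let $\sigma=2^{-d}$ for an integer $1\le d\le k$. Define a thin \emph{slab} and a \emph{band} by
\[
H_w=\{x:|\langle u_x,w\rangle|\le L\sigma\},\qquad
B_w=\{x:1\le|\langle u_x,w\rangle|\le2\}.
\]

\begin{theorem}\label{thm:slab}
Every sum $g$ of GS valuations on $G$ satisfies
\[
\Ex\sum_{x\in B_w}g(x\mid H_w)\le31L\sigma^{-5}g(G).
\]
\end{theorem}

\begin{proof}
Both sides are linear in $g$, so we may assume that $g$ is GS. Apply Lemma~\ref{lem:double} with $s=2^i\sigma$ and $a=32^{-i}/(4L)$, for $i=0,\dots,d-1$. With probability at least $1-k^{-2}$ we get $p[\mu]\le p[\nu]$, where
\[
\mu=\frac1{4L}\mu_\sigma^w,\qquad\nu=\frac{\sigma^5}{4L}\mu_1^w .
\]
We have $\mu(G\setminus H_w)\le ke^{-L}<1$, and $\nu(x)\ge\sigma^5/(4e^2L)\ge\sigma^5/(30L)$ for $x\in B_w$. On this event, parts (c) and (b) of Corollary~\ref{cor:prices} give
\[
\sum_{x\in B_w}g(x\mid H_w)\le\sum_{x\in B_w}p_x[\nu]\le30L\sigma^{-5}g(G).
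\]
The sum never exceeds $kg(G)$, so the complementary event contributes at most $g(G)/k$.
\end{proof}

\subsection{Gap of $m^{1/4-o(1)}$ between GS and Submodular}

We first construct a submodular valuation on $G$ that violates Theorem~\ref{thm:slab}. Call a quantity \emph{small} if it is at most $\exp(O(\sqrt{\ln k\ln\ln k}))$.

\begin{proposition}\label{prop:gadget}
There are a submodular valuation $\phi$ on $G$, a family $\mathcal H$ of at most $(2k+1)^n$ subsets of $G$, a set $\mathcal P\subseteq\mathcal H\times G$, and a small number $\Gamma$, such that:
\begin{enumerate}
\item $\Delta=\phi(G)$ is small, and $\phi(x\mid H)\ge1$ for every $(H,x)\in\mathcal P$.
\item For every sum $g$ of GS valuations on $G$, some $(H,x)\in\mathcal P$ has $g(x\mid H)\le\Gamma g(G)/k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa=\lceil\sqrt{\ln k/\ln\ln k}\rceil$, and let $\sigma$ be the largest power of two with $L\sigma\le k^{-1/(2\kappa)}$. Then $1/\sigma$ and $n^\kappa$ are small. Call $w$ \emph{typical} if $\|w\|^2\le2n$ and $w$ lies on none of the $2k$ hyperplanes $\langle u_x,w\rangle=\pm L\sigma$. Let
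\[
\mathcal H=\{H_w:w\text{ typical}\},\qquad
\mathcal P=\{(H_w,x):w\text{ typical},\ x\in B_w\}.
\]
The hyperplanes cut $\reals^n$ into at most $(2k+1)^n$ regions, and $H_w$ is constant on each region. This bounds $|\mathcal H|$.

By Chebyshev's inequality, $w$ is typical with probability at least $1-2/n$. Each item lies in $B_w$ with probability more than $0.27$. Hence $\Ex[|B_w|\,\one\{w\text{ typical}\}]\ge k/4$, and Theorem~\ref{thm:slab} gives item~2 with $\Gamma=124L\sigma^{-5}$.

For item~1, consider the unit vectors $v_x=u_x^{\otimes\kappa}$ in dimension $n^\kappa$. Put $\eta=(2n)^\kappa$ and
\[
Q_S=I+\eta\sum_{y\in S}v_yv_y^{\top},\qquad\phi(S)=\log_{3/2}\det Q_S .
\]
For $x\notin S$ we have $\phi(x\mid S)=\log_{3/2}(1+\eta v_x^{\top}Q_S^{-1}v_x)$. This is nonnegative and nonincreasing in $S$, which gives the classical fact that $\phi$ is a submodular valuation. Its total value is at most $n^\kappa\log_{3/2}(1+\eta k)$, which is small.

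Let $w$ be typical, $H=H_w$ and $x\in B_w$. Then $x\notin H$. The vector $z=w^{\otimes\kappa}$ satisfies $\langle v_y,z\rangle=\langle u_y,w\rangle^\kappa$ for every $y$, so
\[
z^{\top}Q_Hz\le\|w\|^{2\kappa}+\eta k(L\sigma)^{2\kappa}\le2\eta,
\qquad\langle v_x,z\rangle^2\ge1 .
\]
By the Cauchy--Schwarz inequality, $v_x^{\top}Q_H^{-1}v_x\ge\langle v_x,z\rangle^2/(z^{\top}Q_Hz)\ge1/(2\eta)$. Hence $\phi(x\mid H)\ge1$.
\end{proof}

Now let $N=4k^3$ and $M=[N]\times G$. We call $\{b\}\times G$ the \emph{block} $b$. For each $H\in\mathcal H$ we shall partition $[N]$ into $4k^2$ \emph{groups} of size $k$. Let $\mathcal T$ be the set of pairs $(H,A)$ in which $A$ is a group of the partition for $H$. For $J\subseteq\mathcal T$ define its overlap by
\[
\ov(J)=k|J|-\Bigl|\bigcup_{(H,A)\in J}A\Bigr| .
\]
Put $\ell=\lceil\ln|\mathcal T|\rceil+8=O(\log^6k)$.

\begin{claim}\label{cl:expand}
The partitions can be chosen so that $\ov(J)\le\ell|J|$ whenever $|J|\le2k$.
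\end{claim}

\begin{proof}
For each $H$, independently, cut a random permutation of $[N]$ into intervals of length $k$. Fix the positions of $j\le2k$ intervals, and reveal their $jk\le2k^2$ entries one at a time. The overlap is the number of entries that repeat an earlier one. Given the past, each entry is uniform on at least $N-2k^2\ge2k^3$ values, so it is a repetition with probability at most $1/k$. The probability of at least $\ell j$ repetitions is thus at most
\[
\binom{jk}{\ell j}k^{-\ell j}\le(e/\ell)^{\ell j}\le e^{-\ell j}.
\]
The claim follows from a union bound, since $\sum_{j\ge1}|\mathcal T|^je^{-\ell j}<1$.
\end{proof}

Fix such partitions. We start from independent copies of $\phi$ on the blocks,
\[
\Phi(S)=\sum_{b\in[N]}\phi(\{x:(b,x)\in S\}),
\]
and lower the value of every set $A\times H$ with $(H,A)\in\mathcal T$ to at most $K=2\ell\Delta$. The formula follows~\cite{BH}, with $\Phi$ in place of cardinality. Let $U_J=\bigcup_{(H,A)\in J}A\times H$, and define
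\[
F(S,J)=\Phi(S\cup U_J)-\sum_{(H,A)\in J}\bigl(k\phi(H)-K\bigr),\qquad
f(S)=\min\Bigl\{k,\ \min_{|J|\le k}F(S,J)\Bigr\}.
\]

\begin{lemma}\label{lem:f}
The function $f$ is a submodular valuation. Every block has value at most $\Delta$. If $(H,A)\in\mathcal T$ and $(H,x)\in\mathcal P$, then $f(A\times H)\le K$ and $f(A\times\{x\})\ge k-\ell$.
\end{lemma}

\begin{proof}
A block that lies in $i\ge1$ groups of $J$ contributes at most $(i-1)\Delta$ to the difference $\sum_{(H,A)\in J}k\phi(H)-\Phi(U_J)$. Since $\Delta\ge1$, Claim~\ref{cl:expand} gives
\begin{equation}\label{eq:F}
F(S,J)\ge F(\emptyset,J)\ge K|J|-\Delta\ov(J)\ge\ell|J|\qquad(|J|\le2k).
\end{equation}
In particular $f(\emptyset)=0$. Monotonicity is clear.

We check that $f(S)+f(S')\ge f(S\cup S')+f(S\cap S')$. If $f(S)$ or $f(S')$ equals $k$, this follows from monotonicity and $f\le k$. Otherwise let $J$ and $J'$ attain the two minima. As $\Phi$ is monotone and submodular,
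\[
F(S,J)+F(S',J')\ge F(S\cup S',J\cup J')+F(S\cap S',J\cap J').
\]
The last term is at least $f(S\cap S')$. The term before it is at least $f(S\cup S')$. This holds by definition if $|J\cup J'|\le k$, and by \eqref{eq:F} otherwise.

The two upper bounds come from $J=\emptyset$ and $J=\{(H,A)\}$. For the lower bound, take any $J$ with $|J|\le k$. At most $\ov(J\cup\{(H,A)\})\le\ell(|J|+1)$ blocks of $A$ lie in a group of $J\setminus\{(H,A)\}$. Every other block $b\in A$ meets $U_J$ in $\emptyset$ or in $\{b\}\times H$. Adding $(b,x)$ therefore raises the term of $b$ in $\Phi$ by at least $\phi(x\mid H)\ge1$. With \eqref{eq:F}, this gives
\[
F(A\times\{x\},J)\ge\ell|J|+k-\ell(|J|+1)=k-\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g$ be a sum of GS valuations with $g\le f\le\rho g$. Then $\bar g(S)=\frac1N\sum_bg(\{b\}\times S)$ is a sum of GS valuations on $G$, and $\bar g(G)\le\Delta$. Proposition~\ref{prop:gadget} gives a pair $(H,x)\in\mathcal P$ with $\bar g(x\mid H)\le\Gamma\Delta/k$. By averaging, some group $A$ in the partition for $H$ satisfies
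\[
\sum_{b\in A}g\bigl((b,x)\mid\{b\}\times H\bigr)\le\Gamma\Delta .
\]
Since $g$ is submodular, $g(A\times\{x\})\le g(A\times H)+\Gamma\Delta\le K+\Gamma\Delta$. Lemma~\ref{lem:f} now yields
\[
\rho\ge\frac{k-\ell}{(2\ell+\Gamma)\Delta}\ge k\exp\bigl(-O(\sqrt{\ln k\ln\ln k})\bigr).
\]
There are $4k^4$ items. For general $m$, take $k=\lfloor(m/4)^{1/4}\rfloor$ and add items of value zero.
\end{proof}

\subsection{Polynomial Gap between GS and Coverage}

Here we need a property of a single GS valuation: its utility under a uniform price is submodular in the set of available items. The notation of this subsection is independent of the preceding one.

\begin{proof}[Proof of Theorem~\ref{thm:coverage}]
Let $s=2^{16}$, $q=2^{36}$, $n=8\ell$ and $M=[q]^n$. Let $f(S)$ be the expected size of the projection of $S$ to a uniformly random set of $\ell$ coordinates. This is a coverage valuation. Suppose that $g$ is GS and $g\le f\le\rho g$. Put $t=e^{-\ell/8}$ and
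\[
h(S)=\max_{X\subseteq S}\bigl(g(X)-t|X|\bigr).
\]
Then $h(S)+t|S|$ is the convolution of $g$ with an additive valuation. By Lemma~\ref{lem:closure}, $h$ is a submodular valuation. Clearly $g(S)-t|S|\le h(S)\le f(S)$.

Given lists $Y_1,\dots,Y_n\subseteq[q]$ of size at most $s$, call coordinate $i$ of an item $y$ \emph{bad} if $y_i\notin Y_i$. A \emph{ball} is the set of items with at most $n/4$ bad coordinates, for some choice of lists.

We first show that every ball $T$ has $h(T)\le2^{-\ell}q^\ell$. For $y\in T$, Hoeffding's inequality shows that a random set of $\ell$ coordinates contains more than $\ell/2$ bad ones with probability at most $t$. For a fixed set of coordinates, at most $2^\ell q^{\ell/2}s^\ell=2^{-\ell}q^\ell$ projections have at most $\ell/2$ bad coordinates. Hence $f(X)\le2^{-\ell}q^\ell+t|X|$ for every $X\subseteq T$, as required.

Next we find a ball over which marginal values of $h$ are low on average. A greedy choice gives a code $\mathcal C\subseteq[s]^n$ of size at least $s^{n/4}2^{-n}$ in which distinct words agree in at most $n/4$ coordinates. Choose independent uniformly random maps $\psi_i:[s]\to[q]$, and let $\psi(c)=(\psi_i(c_i))_{i\le n}$. For $c\in\mathcal C$, let $T_c$ be the ball with lists $Y_i=\psi_i([s]\setminus\{c_i\})$. It contains $\psi(c')$ for every other word $c'$, so by submodularity
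\[
\sum_{c\in\mathcal C}h(\psi(c)\mid T_c)\le h(\psi(\mathcal C))\le f(\psi(\mathcal C))\le s^\ell .
\]
The item $\psi(c)$ is uniform in $M$ and independent of $T_c$. Hence some ball $T$ satisfies $\Ex_x\,h(x\mid T)\le s^\ell/|\mathcal C|\le2^{-n}$, where $x$ is uniform in $M$.

Finally, let $X$ consist of $q^\ell$ independent uniform samples from $M$. Then $\Ex f(X)\ge q^\ell/2$, while
\[
\Ex g(X)\le tq^\ell+h(T)+2^{-n}q^\ell\le3tq^\ell .
\]
Thus $\rho\ge e^{\ell/8}/6\ge m^{1/1600}/6$ for $m=2^{288\ell}$. Other values of $m$ follow by adding items of value zero.
\end{proof}

\section{Upper Bounds for Submodular Valuations}

In this section $f$ is a submodular valuation on $m\ge2$ items, and $\lambda=(m\ln m)^{1/3}$. Section~\ref{sec:scale} constructs one matroid for each scale of marginal values and each set size. Section~\ref{sec:combine} combines these matroids.

\subsection{Approximating a Single Scale by a Matroid}\label{sec:scale}

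The next lemma is a submodular version of the sampling lemma of Karger, Klein and Tarjan~\cite{KKT}. To make it hold for all sets at once, we replace each set by a short greedy certificate. A similar device is used in~\cite{GHRU}.

\begin{lemma}\label{lem:sample}
Let $A_1,A_2,\dots$ be disjoint sets of items, called cells. Sample each cell independently with probability $\pi>0$. Let $T$ be the union of the sampled cells, and let $Z=\{x:f(x\mid T)\le1/2\}$. With probability at least $2/3$, for every $S\subseteq M$ the set $S\setminus Z$ meets at most $192f(S)\ln m/\pi$ cells.
\end{lemma}

\begin{proof}
Call a set $P$ a \emph{certificate} if $|P|\le4f(P)$. Put $C_P=\{x:f(x\mid P)\le1/4\}$ and $j(P)=\lfloor4f(P)\rfloor+1$.

Fix a certificate $P$ and let $j=j(P)$. Scan the cells in order, maintaining a set $W\subseteq T\cap C_P$ that is initially empty. A cell is \emph{active} if, when it is reached, it contains an item $x\in C_P$ with $f(x\mid W)>1/2$. Only then do we reveal whether the cell is sampled. If it is both active and sampled, we add one such $x$ to $W$. At all times
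\[
|W|/2\le f(W)\le f(P)+|W|/4 ,
\]
so fewer than $j$ active cells are sampled. An inactive cell $A_i$ satisfies $A_i\cap C_P\subseteq Z$, because $W\subseteq T$.

Suppose that $C_P\setminus Z$ meets at least $b=\lceil32j\ln m/\pi\rceil$ cells. Then at least $b$ cells are active, and fewer than $j$ of the first $b$ are sampled. By the Chernoff bound, this has probability at most $e^{-b\pi/8}\le m^{-4j}$. A certificate with $j(P)=j$ has fewer than $j$ items, so there are at most $(m+1)^{j-1}\le m^{2j}$ of them. Since $\sum_{j\ge1}m^{-2j}\le1/3$, with probability at least $2/3$ every set $C_P\setminus Z$ meets at most $32j(P)\ln m/\pi$ cells.

Now consider any $S$. If $f(S)\le1/2$, then $S\subseteq Z$. Otherwise, build $P\subseteq S$ by adding items of marginal value more than $1/4$ for as long as possible. Then $P$ is a certificate, $S\subseteq C_P$, and $j(P)\le4f(S)+1\le6f(S)$.
\end{proof}

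Call a set $I$ \emph{$t$-independent} if $f(X)\ge t|X|$ for every $X\subseteq I$. Let $C=3073$.

\begin{lemma}\label{lem:scale}
For every $t>0$ and every integer $1\le R\le m$, there is a matroid rank function $r\le R$ such that:
\begin{enumerate}
\item $r(I)\ge R/2$ for every $t$-independent set $I$ of size $R$.
\item $t\,r(S)\le C\lambda f(S)$ for every $S$, and $r(S)=0$ if $f(S)\le t/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, assume $t=1$. If $R\le\lambda$, take $r(S)=\min\{R,|\{x\in S:f(x)>1/2\}|\}$. Assume now that $R>\lambda$, and let $K=\lceil R/\lambda\rceil\le2R/\lambda$.

As long as the remaining items contain a set $A$ with $f(A)\le K$ and $|A|>\lambda f(A)$, remove it and make it a cell. Let $A_1,A_2,\dots$ be the cells and let $U$ be the remainder. Then $\sum_if(A_i)\le m/\lambda$.

Apply Lemma~\ref{lem:sample} with $\pi=\min\{1,\lambda R/(8m)\}$. By subadditivity $\Ex f(T)\le R/8$, so $f(T)\le R/4$ with probability at least $1/2$. Fix an outcome for which this bound and the conclusion of the lemma both hold. Define
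\begin{equation}\label{eq:r}
r(S)=\min\Bigl\{R,\ |(S\cap U)\setminus Z|+\sum_i\min\{K,|(S\cap A_i)\setminus Z|\}\Bigr\}.
\end{equation}
This is the rank function of a truncated partition matroid.

Let $I$ be $1$-independent of size $R$. Then $|I\cap A_i|\le f(A_i)\le K$ for every $i$, so $r(I)=|I\setminus Z|$. Moreover
\[
|I\cap Z|\le f(I\cap Z)\le f(T)+|I\cap Z|/2 ,
\]
so $|I\cap Z|\le R/2$. This proves item~1.

For item~2, a set with $f(S)\le1/2$ lies in $Z$ and has rank zero. If $f(S)>K$, then $r(S)\le R\le\lambda f(S)$. Suppose that $f(S)\le K$. Then $|S\cap U|\le\lambda f(S)$, since otherwise $S\cap U$ could have been made a cell. If $\pi=1$, all cells lie in $Z$ and contribute nothing to \eqref{eq:r}. If $\pi<1$, they contribute at most
\[
K\cdot\frac{192f(S)\ln m}{\pi}\le\frac{2R}{\lambda}\cdot\frac{8m}{\lambda R}\cdot192f(S)\ln m=3072\,\lambda f(S).\qedhere
\]
\end{proof}

\subsection{Approximability of Submodular within a Ratio $\tilde O(m^{1/3})$}\label{sec:combine}

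Let $R$ range over the powers of two in $[1,m]$. Let $t$ range over the powers of two that lie in $[f(x)/(2m),f(x)]$ for some item $x$. There are $O(m\log^2m)$ pairs $(t,R)$. For each pair let $r_{t,R}$ be given by Lemma~\ref{lem:scale}, and put $h_{t,R}=t\,r_{t,R}/(C\lambda)$. Then $h_{t,R}\le f$.

\begin{lemma}\label{lem:sandwich}
For every set $S$,
\[
\frac{f(S)}{8C\lambda(1+\ln m)}\le\max_{t,R}h_{t,R}(S)\le\sum_{t,R}h_{t,R}(S)\le O(\log^2m)\,f(S).
\]
\end{lemma}

\begin{proof}
We may assume that $f(S)>0$. Order $S$ greedily, always taking an item of largest marginal value, and let $a_1\ge a_2\ge\cdots$ be the resulting marginals. Choose $i$ that maximizes $ia_i$. Then $ia_i\ge f(S)/(1+\ln m)$ and $a_i\ge a_1/m$. Round $a_i$ and $i$ down to powers of two $t$ and $R$. This pair is in our range, because $a_1$ is the value of an item. By submodularity, the first $R$ items form a $t$-independent set. Hence $t\,r_{t,R}(S)\ge tR/2\ge ia_i/8$, which is the first inequality.

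For the last inequality, fix $R$. The terms with $t\ge2f(S)$ vanish. Each term is at most $tm$, so those with $t\le f(S)/m$ sum to at most $2f(S)$. There are $O(\log m)$ other terms, each at most $f(S)$. Finally, $R$ takes $O(\log m)$ values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We combine the scales by convolution, as in~\cite[Section~4.2]{DFFP}. The convolution $W$ of all the functions $h_{t,R}$ is GS by Lemma~\ref{lem:closure}, and it lies between their maximum and their sum. By Lemma~\ref{lem:sandwich}, dividing $W$ by a suitable factor of order $\log^2m$ gives an approximation of $f$ within $O(\lambda\log^3m)=O(m^{1/3}\log^{10/3}m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sketch}]
The function $\max_{t,R}h_{t,R}$ approximates $f$ within $O(\lambda\log m)$. It is described by listing the $O(m\log^2m)$ pairs $(t,R)$, together with a partition of the items for each pair. This is the required sketch.

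For coverage, by Lemma~\ref{lem:sandwich} it suffices to approximate each $r_{t,R}$ within a constant by a coverage function, and then to scale and add the results. Each $r_{t,R}$ has the form \eqref{eq:r}, possibly with no cells. Give every item of $U\setminus Z$ a slot of its own. Give every cell $K$ slots, and place each of its items outside $Z$ in a random one of them. Then send every slot to a random one of $R$ bins. The expected number of bins reached by $S$ is a coverage function, and it is at most $r(S)$.

Throwing $a$ balls into $b$ bins occupies at least $(1-1/e)\min\{a,b\}$ bins in expectation. Let $y$ be the second argument of the outer minimum in \eqref{eq:r}. We may assume that $y>0$. The number $Y$ of slots occupied by $S$ satisfies $Y\le y$ and $\Ex Y\ge(1-1/e)y$. Since $\min\{R,Y\}\ge r(S)Y/y$, the expected number of bins reached is at least $(1-1/e)^2r(S)$.
\end{proof}

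\end{document}
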